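\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tF}{\tilde F}
\newcommand{\brak}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theoremAlpha}{Theorem}
\renewcommand{\thetheoremAlpha}{\Alph{theoremAlpha}}
\newtheorem{corollaryAlpha}[theoremAlpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
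\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Power-law lower bounds on the Lyapunov exponent for Euler-like stochastic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a quadratic, energy- and volume-preserving vector field, perturbed by damping of size $\eps$ and additive noise of variance $\eps$. Bedrossian, Blumenthal and Punshon-Smith proved that the top Lyapunov exponent satisfies $\lambda_1^\eps/\eps\to\infty$ if the process of tangent directions is hypoelliptic. We prove $\lambda_1^\eps\ge c\,\eps^{1-\kappa}$, with an explicit $\kappa>0$ and with no hypothesis on tangent directions. It is enough that the equation itself satisfy H\"ormander's condition and that the nonlinearity have no linear first integral. This gives $\lambda_1^\eps\ge c\,\eps^{3/7}$ for Lorenz 96 in every dimension $n\ge4$, and chaos at small viscosity for Galerkin truncations of the Navier--Stokes equations in two and three dimensions. No power better than $\eps^{1/3}$ holds throughout the class. We prove the bound $c\,\eps^{1/3}$ when the inviscid flow satisfies a rank condition and has invariant tori of positive measure.
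\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Weakly damped fluid models are expected to depend sensitively on their initial data, in the sense of having a positive Lyapunov exponent. This is hard to prove even with random forcing. The damping contracts volume, so criteria of Furstenberg type, which show that the exponents are not all equal, do not determine the sign of the largest one. Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} overcame this difficulty for a class of bilinear systems by means of a Fisher information identity. Their theorem has two limitations. It is proved by compactness, so it gives no rate. It also assumes H\"ormander's condition on the sphere bundle, which is difficult to verify for a given model.

In this paper we remove both limitations. The proof has three ingredients:
\begin{itemize}
\item[(i)] a one-sided form of the Fisher information identity, for the process of \emph{covector} directions, which does not require that process to be hypoelliptic;
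\item[(ii)] an estimate showing that, when the Fisher information is small, the covector is rarely almost orthogonal to the drift;
\item[(iii)] a test function showing that shearing between energy shells makes it almost orthogonal to the drift most of the time.
\end{itemize}

\subsection{Overview of results}

We study the \emph{Euler-like} systems of \cite{BBPS},
\begin{equation}\label{eq:SDE}
\dee x_t=\big(B(x_t,x_t)+\eps Ax_t\big)\,\dee t+\sqrt\eps\sum_{k=1}^rX_k\,\dee W^k_t,\qquad x_t\in\R^n,\quad \eps\in(0,1).
\end{equation}
Here $B$ is symmetric and bilinear, and the vector field $B(x):=B(x,x)$ satisfies $x\cdot B(x)=0$ and $\operatorname{div}B=0$. The matrix $A$ is symmetric and negative definite, the forcing vectors $X_k\in\R^n$ are constant and nonzero, and the $W^k$ are independent standard Wiener processes.

Let $\cP_1=\{X_1,\dots,X_r\}$. For $j\ge2$, let $\cP_j$ consist of the vectors $B(P,P')$ with $P\in\cP_i$, $P'\in\cP_{j-i}$ and $1\le i<j$.

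\begin{assumption}\label{ass}
For some $d\ge2$, the set $\cP_2\cup\dots\cup\cP_d$ spans $\R^n$.
\end{assumption}

By Lemma \ref{lem:span}, this says exactly that $B,X_1,\dots,X_r$ satisfy the parabolic H\"ormander condition on $\R^n$ and that $B$ has no nonzero linear first integral. It follows from the hypotheses of \cite[Theorem C]{BBPS}. Under Assumption \ref{ass} there is a unique stationary measure $\mu^\eps$, and the stochastic flow $\Phi^t$ has a top Lyapunov exponent
\[
\lambda_1^\eps=\lim_{t\to\infty}\frac1t\log\|D_x\Phi^t\|\qquad\text{almost surely, for $\mu^\eps$-a.e. }x.
\]

A \emph{bracket of $B$ of order $j$} is a vector field $[Z_1,[Z_2,\dots,[Z_l,B]\dots]]$, $l\ge0$, in which each $Z_i$ is either $B$ or a forcing vector, and exactly $j$ of the $Z_i$ are forcing vectors. Let $m$ be the least integer such that the brackets of order at most $m$ span $\R^n$ at \emph{one} point. Then $1\le m\le d$. The case $m=1$ includes every system whose linearization is controllable along some inviscid trajectory by the fields $[X_k,B]$.

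\begin{theoremAlpha}\label{thm:main}
Under Assumption \ref{ass} there are $c,\eps_0>0$ such that
\[
\lambda_1^\eps\ge c\,\eps^{1-\kappa}\quad\text{for all }\eps\in(0,\eps_0),\qquad \kappa=\frac{4}{2d(m+1)-m}.
\]
If $A$ is a multiple of the identity, the same holds with $\kappa=4/(3m+4)$.
\end{theoremAlpha}

The idea is as follows. For a covector $\eta$ transported by the flow, $q=\eta\cdot B(x)$ is conserved by the inviscid dynamics, while $p=\eta\cdot x$ obeys $\dot p=-q$. In a stationary state this forces $q$ to be small. For scalar damping we find that typically $|q|\lesssim\lambda^{2/3}|\eta|$, where $\lambda=|\lambda_1^\eps|+\eps$. On the other hand, the Fisher information is at most of order $\lambda/\eps$, and this implies that typically $|q|\gtrsim(\eps/\lambda)^{m/2}|\eta|$. Comparing the two bounds gives the theorem.

\begin{remark}
The condition on linear first integrals cannot be dropped. Take $B(y,z)=(0,yz^\perp)$ on $\R\times\R^2$, with $A=-\mathrm{Id}$ and noise in all directions. Then $1\le e^{\eps t}\|D_x\Phi^t\|\le1+\int_0^t|z_s|\,\dee s$, so $\lambda_1^\eps=-\eps$.
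\end{remark}

\begin{remark}\label{rem:scaling}
Theorem C of \cite{BBPS} is stated without the factor $\sqrt\eps$ in front of the noise. By rescaling, the exponent of that equation is $\eps^{-1/2}\lambda_1^{\eps^{3/2}}$, so Theorem \ref{thm:main} bounds it below by $c\,\eps^{1-3\kappa/2}$.
\end{remark}

\subsubsection*{Application to fluid models}

The Lorenz 96 model is
\begin{equation}\label{eq:L96}
\dee u_k=\big((u_{k+1}-u_{k-2})u_{k-1}-\eps u_k\big)\dee t+\sqrt\eps\,\sigma_k\,\dee W^k_t,\qquad k\in\mathbb Z/n\mathbb Z.
\end{equation}

\begin{corollaryAlpha}\label{cor:L96}
If $n\ge4$ and $\sigma_1\sigma_2\neq0$, then \eqref{eq:L96} satisfies $\lambda_1^\eps\ge c\,\eps^{3/7}$ for all small $\eps$.
\end{corollaryAlpha}

Next, consider the Navier--Stokes equations with viscosity $\eps$ on a rectangular torus, truncated to the Fourier modes with $0<|k|_\infty\le N$. They have the form \eqref{eq:SDE}, with $B$ the truncated Euler nonlinearity and $A=\Delta$. We call the forcing \emph{hypoelliptic} if $B,X_1,\dots,X_r$ satisfy the parabolic H\"ormander condition. A few low modes suffice for this; see \cite{EM,Rom}.

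\begin{corollaryAlpha}\label{cor:NSE}
Consider such a truncation, with $N\ge2$ in two dimensions or $N\ge1$ in three dimensions. For every hypoelliptic forcing there are $c,\kappa>0$ such that $\lambda_1^\eps\ge c\,\eps^{1-\kappa}$ for all small $\eps$. If the forcing vectors span the phase space, then $\lambda_1^\eps\ge c\,\eps^{3/5}$.
\end{corollaryAlpha}

\subsubsection*{The optimal exponent}

We say that $B$ has \emph{invariant tori of positive measure} if some open subset of $\R^n$ has smooth coordinates $(\vartheta,y)\in\mathbb T^l\times O$, with $O\subset\R^{n-l}$ open, such that
\[
B=\Omega(y)\cdot\partial_\vartheta\quad\text{on }\mathbb T^l\times K
\]
for a smooth map $\Omega:O\to\R^l$ and a compact set $K\subset O$ of positive measure. This covers integrable flows, and also the Cantor families produced by KAM theory.

\begin{theoremAlpha}\label{thm:sharp}
\leavevmode
\begin{itemize}
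\item[(a)] Suppose that Assumption \ref{ass} holds, that $m=1$, and that $B$ has invariant tori of positive measure. Then $\lambda_1^\eps\ge c\,\eps^{1/3}$ for all small $\eps$.
\item[(b)] Let $B(x)=x\times Mx$ on $\R^3$, with $M$ diagonal with distinct entries, and let $A=-\mathrm{Id}$ and $X_k=e_k$ for $k=1,2,3$. This system satisfies the hypotheses of \cite[Theorem C]{BBPS}, and for all small $\eps$,
\[
c\,\eps^{1/3}\le\lambda_1^\eps\le C\eps^{1/3}\log^2(1/\eps).
\]
\end{itemize}
\end{theoremAlpha}

\subsection{Relation to earlier work}

The closest result is \cite[Theorem C]{BBPS}, which gives $\lambda_1^\eps/\eps\to\infty$ under projective hypoellipticity. That paper verifies the hypothesis for Lorenz 96 with $n\ge7$, and it proposes a bound of the form $\eps^{1-\kappa}$ as a problem. Bedrossian and Punshon-Smith \cite{BPS} verified the hypothesis for two-dimensional Galerkin--Navier--Stokes with $N\ge392$, by a computer-assisted proof, and suggested the three-dimensional case as an extension. Bedrossian and Wu \cite{BW} adapted the method to non-dissipative equations. We know of no earlier power law for this class, and of no earlier proof of positivity for the three-dimensional truncations. The asymptotics of Hairer and Stacy \cite{HS} for these models concern a different quantity, the exponent transverse to an invariant subspace.

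Two of our main ideas come from \cite{BBPS}: the use of Fisher information, and the use of homogeneity to produce shear. Proposition \ref{prop:FI} is a one-sided version of their identity, which in turn descends from the entropy formulas of Furstenberg, Ledrappier and Baxendale \cite{Fur,Led,Bax89}. In place of their Sobolev estimate we use Proposition \ref{prop:anti}. Its proof combines a H\"ormander-type weighting of brackets \cite{Hor} with the mixed terms familiar from hypocoercivity \cite{Vil}. Deducing non-concentration from a bound on one derivative of a density is standard; Drogin \cite{Dro} uses it to estimate Lyapunov gaps of random matrix products.

The power $1/3$ goes back to work on nilpotent linear systems by Auslender and Mil'shtein \cite{AM} and by Pinsky and Wihstutz \cite{PW}. Baxendale and Goukasian \cite{BG} and Baxendale \cite{Bax26} obtained precise asymptotics of this order for planar Hamiltonian systems. Nguyen Thu Lam and Kurchan \cite{LK} derived the same scaling for integrable systems by physical arguments. The anisotropic norms in Sections \ref{sec:shear} and \ref{sec:sharp} are modeled on the Pinsky--Wihstutz rescaling.

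\subsection{What remains open}

The natural conjecture is that $\lambda_1^\eps\ge c\,\eps^{1/3}$ whenever Assumption \ref{ass} holds. By Remark \ref{rem:scaling}, this would mean that at fixed noise the exponent stays bounded away from zero as the damping vanishes. We prove the conjecture only in the setting of Theorem \ref{thm:sharp}(a). For systems with $m=1$ and scalar damping, our results place the best general exponent in $[1/3,3/7]$. The loss occurs in Proposition \ref{prop:anti}, whose bound is only linear in the scale $\tau$ because $\{q=0\}$ is a hypersurface. Individual chaotic models should have much larger exponents, and our constants are not uniform in the dimension.

\subsection{Plan of the paper}

Section \ref{sec:prelim} collects preliminaries. Ingredients (i), (ii) and (iii) are established in Sections \ref{sec:FI}, \ref{sec:anti} and \ref{sec:shear}, and the last of these ends with the proof of Theorem \ref{thm:main}. The corollaries are proved in Section \ref{sec:models}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

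\section{Preliminaries}\label{sec:prelim}

We write $F(x)=B(x)+\eps Ax$ and $[Y,Z]=\ad_YZ=DZ\,Y-DY\,Z$. Brackets of $F$ of order $j$ are defined as for $B$, with $F$ in place of $B$ throughout. The constants $c,C>0$ may depend on $B,A,X_k$ and on fixed cutoffs. They never depend on $\eps$ or on the scales $\tau,\theta$ introduced below.

\subsection{The spanning assumption}

\begin{lemma}\label{lem:span}
\leavevmode
\begin{itemize}
\item[(a)] For $j\ge2$, each element of $\cP_j$ is a linear combination of brackets of $F$ of order $j$, with constant coefficients independent of $\eps\in[0,1]$.
\item[(b)] Assumption \ref{ass} holds if and only if $B,X_1,\dots,X_r$ satisfy the parabolic H\"ormander condition on $\R^n$ and no $a\ne0$ satisfies $a\cdot B\equiv0$.
\item[(c)] The uniform projective H\"ormander condition of \cite[Theorem C]{BBPS} implies Assumption \ref{ass}.
\end{itemize}
\end{lemma}

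\begin{proof}
For constant vectors $P,P'$ we have $2B(P,P')=\ad_P\ad_{P'}F$. By induction and the Jacobi identity, if $P\in\cP_i$ then $\ad_P$ is a noncommutative polynomial in $\ad_F$ and the $\ad_{X_k}$, homogeneous of degree $i$ in the latter. This proves (a).

Let $\mathcal V$ be the span of all the $\cP_j$, $j\ge1$. The fields $B$ and $X_k$ are tangent to $\mathcal V$, so the H\"ormander condition forces $\mathcal V=\R^n$. The converse follows from (a). When $\mathcal V=\R^n$, the sets $\cP_j$ with $j\ge2$ have the same span as the range of $B$. This proves (b).

The condition in (c) involves finitely many brackets, each polynomial in $\eps$, so it persists at $\eps=0$. There the lifts to the sphere bundle are tangent to $\mathcal V\times\mathbb S^{n-1}$, and also to $\{a\cdot v=0\}$ whenever $a\cdot B\equiv0$. Hence $\mathcal V=\R^n$ and $a=0$.
\end{proof}

\subsection{The stationary measure}

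From now on Assumption \ref{ass} is in force. By Lemma \ref{lem:span}(a), the following result applies.

\begin{theorem}[Bedrossian--Liss {\cite[Theorem 1.2 and the remark after it]{BL}}]\label{thm:BL}
Suppose that $F,X_1,\dots,X_r$ satisfy the parabolic H\"ormander condition uniformly for $\eps\in[0,1]$ and for $x$ in bounded sets. Then \eqref{eq:SDE} has a unique stationary probability measure $\mu=\mu^\eps$, and its density satisfies $\rho^\eps(x)\le Ce^{-c|x|^2}$ for all $\eps\in(0,1)$. On each ball, $\rho^\eps$ is bounded below by a positive constant for all sufficiently small $\eps$.
\end{theorem}

Let $J_t=D_x\Phi^t$. Then
\[
\det J_t=e^{\eps t\tr A},\qquad \log\|J_t^{\pm1}\|\le C\int_0^t(1+|x_s|)\,\dee s.
\]
By the subadditive ergodic theorem, when $x_0$ has law $\mu$ the limit defining $\lambda_1=\lambda_1^\eps$ exists almost surely and in mean. Moreover $n\lambda_1\ge\eps\tr A$.

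\subsection{The projective process for covectors}

A covector evolves by $\eta_t=J_t^{-T}\eta_0$, that is, $\dot\eta_t=-DF(x_t)^T\eta_t$. The process $w_t=(x_t,\eta_t/|\eta_t|)$ is a Feller process on $\cM=\R^n\times\mathbb S^{n-1}$. We identify functions on $\cM$ with functions of $(x,\eta)$ that are homogeneous of degree zero in $\eta$. The generator of $w_t$ is then
\[
\tF+\frac\eps2\sum_kX_k^2,\qquad \tF=F\cdot\nabla_x-(DF^T\eta)\cdot\nabla_\eta,
\]
where $X_k$ acts by differentiation in $x$ at fixed $\eta$.

For a vector field $Y$, put $\ell_Y=\eta\cdot Y(x)$. Then
\begin{equation}\label{eq:ell}
\tF\ell_Y=\ell_{[F,Y]},\qquad X_k\ell_Y=\ell_{[X_k,Y]}.
\end{equation}
The two main observables are $q=\eta\cdot F(x)$ and $p=\eta\cdot x$. Since $DB(x)x=2B(x)$,
\begin{equation}\label{eq:shear}
\tF q=0,\qquad \tF p=-\ell_B=-q+\eps\,\eta\cdot Ax.
\end{equation}
This is the dual, infinitesimal form of the shearing identity in \cite[Section 6.2]{BBPS}.

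\section{Fisher information inequality for covectors}\label{sec:FI}

Define
\begin{equation}\label{eq:I}
I=1+\frac{2n}{\eps}\big((n-1)\lambda_1-\eps\tr A\big)\ \ge1.
\end{equation}
For any $\kappa>0$, a bound $I\ge c\,\eps^{-\kappa}$ gives $\lambda_1\ge c\,\eps^{1-\kappa}$ for small $\eps$. So our task is to bound $I$ from below.

\begin{proposition}\label{prop:FI}
The process $w_t$ has a stationary probability measure $\nu$, with $x$-marginal $\mu$, such that for all $\phi\in C_c^\infty(\cM)$,
\begin{align}
\Big|\int X_k\phi\,\dee\nu\Big|&\le\sqrt I\,\|\phi\|_{L^2(\nu)},\qquad 1\le k\le r,\label{eq:FI1}\\
\Big|\int\tF\phi\,\dee\nu\Big|&\le\frac\eps2\sqrt I\sum_k\|X_k\phi\|_{L^2(\nu)}.\label{eq:FI2}
\end{align}
\end{proposition}

\begin{proof}
Let $x_0$ have law $\mu$, and let $\eta_0$ be independent and uniform on the sphere. For a fixed noise path, the map $w_0\mapsto w_t$ has Jacobian
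\[
\det J_t\cdot\det J_t^{-T}\cdot|\eta_t|^{-n}=|\eta_t|^{-n}.
\]
Hence $w_t$ has a density $f_t$. Put $S(t)=-\int f_t\log f_t$. We have $\sup_tS(t)<\infty$, because $x_t$ has law $\mu$ and the sphere is compact. Also $S(0)$ is finite by Theorem \ref{thm:BL}, and $S(t)\ge S(0)-n\E\log|\eta_t|>-\infty$ by concavity of entropy.

Fix $t\ge0$ and $h>0$, and let $\omega$ be the path of noise increments on $[t,t+h]$. Given $\omega$, the variable $w_{t+h}$ has a density $g_\omega$ satisfying
\[
g_\omega(w_{t+h})=f_t(w_t)\big(|\eta_{t+h}|/|\eta_t|\big)^n.
\]
The relative entropy of the law of $(\omega,w_{t+h})$ with respect to the product of its marginals is therefore
\[
H=\E\log\frac{g_\omega(w_{t+h})}{f_{t+h}(w_{t+h})}=S(t+h)-S(t)+n\E\log\frac{|\eta_{t+h}|}{|\eta_t|}.
\]
Consider
\[
G=\phi(w_{t+h})(W^k_{t+h}-W^k_t)-\frac h2\phi(w_{t+h})^2.
\]
Under the product law $e^G$ has mean one, so the variational inequality for relative entropy gives $\E G\le H$. By It\^o's formula,
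\[
\E\big[\phi(w_{t+h})(W^k_{t+h}-W^k_t)\big]=\sqrt\eps\int_t^{t+h}\E X_k\phi(w_s)\,\dee s+O(h^{3/2}),
\]
uniformly in $t$. Summing over a partition of $[0,T]$ and letting $h\to0$, we obtain
\[
\int_0^T\E\Big[\sqrt\eps\,X_k\phi-\frac12\phi^2\Big](w_s)\,\dee s\le S(T)-S(0)+n\E\log|\eta_T|.
\]

The time averages of the laws of $w_s$ over $[0,T]$ are tight. Let $\nu$ be a limit point as $T\to\infty$. It is stationary and has marginal $\mu$. Since $|\eta_T|\le\|J_T^{-1}\|\le\|J_T\|^{n-1}/\det J_T$, dividing by $T$ gives
\[
\sqrt\eps\int X_k\phi\,\dee\nu\le\frac12\int\phi^2\,\dee\nu+\frac{\eps I}{2}.
\]
Optimizing over real multiples of $\phi$ proves \eqref{eq:FI1}. Stationarity gives $\int\tF\phi\,\dee\nu=-\frac\eps2\sum_k\int X_k^2\phi\,\dee\nu$, so \eqref{eq:FI2} follows from \eqref{eq:FI1}.
\end{proof}

We fix this measure $\nu$. It need not be unique or absolutely continuous.

\begin{lemma}\label{lem:small}
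Let $g\in C^\infty(\cM)$ be a polynomial in $x$ of degree at most $D$. Then, with the convention $0/0=0$, for all $\tau>0$,
\[
\int\frac{\tau^2(X_kg)^2}{g^2+\tau^2(X_kg)^2}\,\dee\nu\le4D^2\tau\sqrt I.
\]
\end{lemma}

\begin{proof}
On a line $t\mapsto(x+tX_k,v)$, the function $g$ is a polynomial in $t$. If it is constant, the integrand vanishes there. Otherwise $|g'/g|\le D/\operatorname{dist}(t,Z)$, where $Z$ is the set of real parts of its roots. The integrand is then at most $\min\{1,\tau^2D^2\operatorname{dist}(t,Z)^{-2}\}$, so its integral along the line is at most $4D^2\tau$.

Let $G\in C_c^\infty(\cM)$ lie between $0$ and the integrand, and put $\phi(x,v)=\int_0^TG(x+tX_k,v)\,\dee t$. Then $0\le\phi\le4D^2\tau$, and \eqref{eq:FI1} gives
\[
\int G\,\dee\nu\le\int G(x+TX_k,v)\,\dee\nu+4D^2\tau\sqrt I.
\]
The integral on the right tends to zero as $T\to\infty$. Finally, the integrand in the statement is an increasing limit of such functions $G$.
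\end{proof}

\section{Uniform anti-concentration via the Fisher information}\label{sec:anti}

Fix a ball $\cB$ centered at the origin. Fix also a smooth, radial, compactly supported function $\psi(x)\in[0,1]$ that equals one on $\cB$, and write $\brak{g}=\int\psi g\,\dee\nu$. In this section and the next, pointwise estimates are understood on $\supp\psi$.

Conservation of energy gives $\tF\psi=O(\eps)$. Applying \eqref{eq:FI2} to $\psi\phi$, we find that for smooth $\phi$,
\begin{equation}\label{eq:inv}
|\langle\tF\phi\rangle|\le C\eps\sqrt I\Big(\sup_{\supp\psi}|\phi|+\sum_k\brak{|X_k\phi|^2}^{1/2}\Big).
\end{equation}

\subsection{A norm adapted to the brackets}

We regard polynomial vector fields as a module over the Noetherian ring $\R[x,\eps]$. Set $\cY_0=\{F\}$. For $1\le j\le d$, let $\cY_j$ be the finite list of fields
\[
\ad_F^i[X_k,Y],\qquad Y\in\cY_{j-1},\quad 1\le k\le r,\quad 0\le i\le i_j.
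\]
Here $i_j$ is chosen so large that the fields with $i=i_j+1$ belong to the module generated by $\cY_j$. This is possible by the ascending chain condition, and it makes that module invariant under $\ad_F$.

By the Leibniz rule and induction, every bracket of $F$ of order $j\le d$ belongs to the module generated by $\cY_0\cup\dots\cup\cY_j$. Put $N_j^2=\sum_{Y\in\cY_j}\ell_Y^2$, so that $N_0=|q|$. Lemma \ref{lem:span}(a) shows that $N_0+\dots+N_d$ never vanishes for $\eta\ne0$, and that
\begin{equation}\label{eq:full}
|\eta|\le C(N_0+\dots+N_d).
\end{equation}

For $0<\tau\le1$, define
\[
\cN^2=\sum_{j=0}^d\tau^{2j}N_j^2,\qquad u_Y=\frac{\tau^j\ell_Y}{\cN}\quad(Y\in\cY_j),\qquad \chi=\chi_\tau=1-\frac{q^2}{\cN^2}=\sum_{j=1}^d\sum_{Y\in\cY_j}u_Y^2.
\]
The functions $u_Y$ and $\chi$ are smooth on $\cM$ and bounded by one. They satisfy
\begin{equation}\label{eq:deriv}
|\tF\log\cN|\le C\chi,\qquad |X_k\log\cN|+|X_ku_Y|\le C\Big(1+\frac{\sqrt\chi}{\tau}\Big).
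\end{equation}
The first bound holds because $\tF q=0$ and $|\tF N_j^2|\le CN_j^2$, by \eqref{eq:ell} and the invariance of the modules. For the second, let $Y\in\cY_j$. If $j<d$, then
\[
\tau^j|X_k\ell_Y|\le\tau^jN_{j+1}\le\tau^{-1}\sqrt\chi\,\cN.
\]
If $j=d$, then $\tau^d|X_k\ell_Y|\le C\tau^d|\eta|\le C\cN$ by \eqref{eq:full}.

\subsection{The main estimate}

\begin{proposition}\label{prop:anti}
For $\eps\le\tau\le1$,
\[
\brak{\chi_\tau}\le C\delta,\qquad\text{where}\quad\delta=\delta(\tau):=\tau\sqrt I+\frac{\eps^2I}{\tau^2}.
\]
\end{proposition}

\begin{proof}
Write $a=\brak\chi$. We may assume that $a\ge\delta$. Fix $1\le j\le d$, $Y\in\cY_{j-1}$ and $k$, and set
\[
u_i=\frac{\tau^j}{\cN}\,\ell_{\ad_F^i[X_k,Y]},\qquad 0\le i\le i_j+1.
\]
Then $|u_i|\le C\sqrt\chi$ for all these $i$. For $i=i_j+1$ this uses the choice of $i_j$.

We begin with $u_0$. Since $\cN^2\ge\tau^{2j-2}\big(\ell_Y^2+\tau^2(X_k\ell_Y)^2\big)$, Lemma \ref{lem:small} with $g=\ell_Y$ gives
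\[
\brak{u_0^2}\le C\tau\sqrt I\le C\delta.
\]

Next, let $0\le i<i_j$. By \eqref{eq:ell},
\[
\tF(u_iu_{i+1})=u_{i+1}^2+u_iu_{i+2}-2u_iu_{i+1}\tF\log\cN.
\]
By \eqref{eq:inv} and \eqref{eq:deriv}, together with $\eps\le\tau$ and $\delta\le a$,
\[
|\langle\tF(u_iu_{i+1})\rangle|\le C\eps\sqrt I\Big(1+\frac{\sqrt a}\tau\Big)\le C\big(\delta+\sqrt{\delta a}\big)\le C\sqrt{\delta a}.
\]
The Cauchy--Schwarz inequality now gives
\[
\brak{u_{i+1}^2}\le C\sqrt{a\brak{u_i^2}}+C\sqrt{\delta a}.
\]
By induction, $\brak{u_i^2}\le Ca(\delta/a)^{2^{-i}}$ for $0\le i\le i_j$. Sum over $i$, $k$, $Y$ and $j$. With $i_*=\max_ji_j$, this gives $a\le Ca(\delta/a)^{2^{-i_*}}$, and hence $a\le C\delta$.
\end{proof}

\begin{corollary}\label{cor:lower}
For every ball $\cB$ centered at the origin and every $\varsigma>0$, there is $c>0$ such that $\eps I\le c$ implies
\[
\nu\big\{x\in\cB,\ |q|<cI^{-m/2}|\eta|\big\}\le\varsigma.
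\]
\end{corollary}

\begin{proof}
Note that $\eps\le\eps\sqrt I\le\eps I$. Take $\tau=b/\sqrt I$, so that $\delta=b+(\eps I)^2/b^2$. Choose first $b$ and then $\eps I$ small. Then $\eps\le\tau\le1$, and Proposition \ref{prop:anti} gives $\nu\{x\in\cB,\ \chi_\tau>1/2\}\le\varsigma/2$. Where $\chi_\tau\le1/2$, we have $\tau^jN_j\le|q|$ for all $j$.

By the definition of $m$, there are $n$ brackets of $F$ of order at most $m$ whose determinant $\Delta(x,\eps)$ satisfies $\Delta(\cdot,0)\not\equiv0$. Cramer's rule gives
\[
|\Delta|\,|\eta|\le C(N_0+\dots+N_m)\quad\text{on }\cB.
\]
The zero set of $\Delta(\cdot,0)$ is Lebesgue null, and $\rho^\eps$ is uniformly bounded. So there is $b'>0$ such that $\mu\{x\in\cB:|\Delta(x,\eps)|<b'\}\le\varsigma/2$ for all small $\eps$. Outside the two exceptional sets, $b'|\eta|\le C\tau^{-m}|q|$.
\end{proof}

\section{Quantitative shearing between energy shells}\label{sec:shear}

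We now show that $q$ is small for most covectors. Let $s=(s_1,\dots,s_r)$, where $s_k=X_kp=\eta\cdot X_k$. For $0<\theta\le1$, put
\[
\cD^2=\cN^2+\theta^2p^2+\theta^2\tau^2|s|^2.
\]

\begin{proposition}\label{prop:shear}
For $\eps\le\tau\le1$ and $0<\theta\le1$,
\[
\brak{\frac{|q|^3}{\cD^3}}\le C\frac\delta\theta+C\eps\tau^{-d}\sqrt\delta.
\]
The last term can be omitted if $A$ is a multiple of the identity.
\end{proposition}

\begin{proof}
We apply \eqref{eq:inv} to
\[
\phi=-UV,\qquad U=\frac q\cN,\qquad V=\frac{\theta p}{\cD}.
\]
Both factors are smooth and bounded by one. Set $\chi'=\theta^2\tau^2|s|^2/\cD^2$. Then
\[
\chi'\le\sum_k\frac{\tau^2s_k^2}{p^2+\tau^2s_k^2},
\]
so Lemma \ref{lem:small} with $g=p$, together with Proposition \ref{prop:anti}, gives $\brak{\chi+\chi'}\le C\delta$.

Since $X_ks=0$, we have $|X_kV|\le2\theta|s_k|/\cD+|X_k\log\cN|$. With \eqref{eq:deriv} this gives $|X_k\phi|\le C(1+\tau^{-1}\sqrt{\chi+\chi'})$. Therefore
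\begin{equation}\label{eq:err}
|\langle\tF\phi\rangle|\le C\eps\sqrt I\Big(1+\frac{\sqrt\delta}{\tau}\Big)\le C\delta.
\end{equation}

Next we bound $\tF\phi$ from below. By \eqref{eq:deriv}, $\tF U=-U\tF\log\cN=O(\chi)$. Also
\[
\tF V=(1-V^2)\frac{\theta\tF p}{\cD}-V\,\frac{\cN\tF\cN+\theta^2\tau^2\,s\cdot\tF s}{\cD^2}.
\]
Here $\tF s_k=-\ell_{[X_k,F]}$, so $|\tF s|\le N_1$. The last term is thus $O(\chi+\sqrt{\chi\chi'})$. Using \eqref{eq:shear} and $1-V^2\ge\cN^2/\cD^2$, we arrive at
\begin{equation}\label{eq:pointwise}
\tF\phi\ge\theta\frac{|q|^3}{\cD^3}-\frac{\theta\eps|\eta\cdot Ax|}{\cD}-C(\chi+\chi').
\end{equation}

It remains to treat the damping term. If $A$ is scalar, it is at most $C\eps|V|\le C\delta$. In general, \eqref{eq:full} gives $|\eta|\le C\cN(1+\tau^{-d}\sqrt\chi)$, so its average is at most $C\delta+C\theta\eps\tau^{-d}\sqrt\delta$. Averaging \eqref{eq:pointwise} and using \eqref{eq:err} completes the proof.
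\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that $I\ge c\,\eps^{-\kappa}$. Since $d\ge2$,
\[
\kappa\le\frac4{3m+4}\le\frac2{m+1}\le1.
\]
Choose $\cB$ with $\mu(\cB)\ge3/4$ for all $\eps$. If $\eps I$ is not small we are done, so we may apply Corollary \ref{cor:lower} with $\varsigma=1/4$. Set
\[
\theta=I^{-m/2},\qquad \tau=b\,\theta/\sqrt I=b\,I^{-(m+1)/2},
\]
where $b\in(0,1)$ is a small constant to be fixed.

If $\tau<\eps$, then $I\ge(b/\eps)^{2/(m+1)}$. If $\eps^2I/\tau^2>b\theta$, then $I^{(3m+4)/2}\ge b^3\eps^{-2}$. Either bound suffices, so we may assume that $\tau\ge\eps$ and $\delta\le2b\theta$.

For small $b$, Proposition \ref{prop:anti} then gives $\nu\{x\in\cB,\ \chi_\tau>1/2\}\le1/4$. Hence, on a set of $\nu$-measure at least $1/4$,
\[
x\in\cB,\qquad \cN\le\sqrt2\,|q|,\qquad \theta|\eta|\le C|q|.
\]
On this set $\cD\le C|q|$. Proposition \ref{prop:shear} now yields
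\[
c_0\le Cb+C\eps\tau^{-d}\sqrt\theta,
\]
with $c_0>0$ and $C$ independent of $b$. Fix $b$ so that $Cb\le c_0/2$. If $A$ is scalar, the last term is absent and this case cannot occur. Otherwise $\eps^2\tau^{-2d}\theta\ge c$, which says that $I^{d(m+1)-m/2}\ge c\,\eps^{-2}$, as required.
\end{proof}

\section{Spanning conditions for Lorenz 96 and Galerkin--Navier--Stokes}\label{sec:models}

\subsection{Lorenz 96}

For $n\ge4$ we have $2B(e_k,e_{k+1})=-e_{k+2}$, so Assumption \ref{ass} holds when $\sigma_1\sigma_2\ne0$. The damping is scalar. Corollary \ref{cor:L96} therefore follows from Theorem \ref{thm:main} and the next lemma, which shows that $m=1$.

\begin{lemma}
For $n\ge4$, the fields $\ad_B^je_k$ with $j\ge1$ and $k=1,2$ span $\R^n$ at some point.
\end{lemma}

\begin{proof}
We expand around the equilibrium $\mathbf 1=(1,\dots,1)$, using the formula
\begin{equation}\label{eq:adj}
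(DB(u)^T\eta)_k=\eta_{k-1}u_{k-2}-\eta_{k+2}u_{k+1}+\eta_{k+1}(u_{k+2}-u_{k-1}).
\end{equation}

\emph{Step 1: the spectrum.} The matrix $L=DB(\mathbf 1)$ has eigenvectors $(\alpha^k)_k$, where $\alpha^n=1$, with eigenvalues $\gamma(\alpha)=\alpha-\alpha^{-2}$. Its transpose has the same eigenvectors and the same spectrum, and $\ker L^T$ consists of the $3$-periodic vectors.

We claim that each nonzero eigenvalue is simple, and that its negative is not an eigenvalue. With $z=\alpha^3$, we have $|\gamma|=|z-1|$ and $\gamma^3=(z-1)^3/z^2$. Suppose that $\gamma(\alpha')=\pm\gamma(\alpha)\ne0$. Then $z'=(\alpha')^3$ equals $z$ or $\bar z$. If $z'\ne z$, then $z\ne\pm1$ and $\gamma(\alpha')^3=-z\gamma(\alpha)^3$, which is impossible. So $z'=z$ and the sign is $+$. Then $(\alpha')^2=\alpha^2$, whence $\alpha'=\alpha$. This proves the claim.

In particular, a solution of $\dot\eta=-L^T\eta$ whose first coordinate is constant lies in $\ker L^T$.

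\emph{Step 2: a family of solutions.} Choose $\alpha$ maximizing $|\gamma(\alpha)|$, and write $\gamma=\gamma(\alpha)$. Since $n\ge4$, we have $\alpha^3\ne1$ and $\gamma\neq0$. Put $y_k=\alpha^k$ and $y'_k=\alpha^{2k}$, and define $\beta$ by $(2\gamma-\gamma(\alpha^2))\beta=\gamma/\alpha$. The complex solution of $\dot u=B(u)$ with $u(0)=\mathbf 1+hy+h^2\beta y'$ is holomorphic in $(t,h)$ near $(0,0)$, and
\[
u=\mathbf 1+he^{\gamma t}y+h^2\beta e^{2\gamma t}y'+O(h^3).
\]

Suppose that the lemma is false. Then all $n\times n$ minors of the fields in question vanish identically on $\mathbb C^n$. By linear algebra over $\mathbb C(h)$, there is a covector, polynomial in $h$ and nonzero at $h=0$, that annihilates all these fields at $u(0)$. Use it as the initial datum for $\dot\eta=-DB(u)^T\eta$. By \eqref{eq:ell}, all time derivatives of $\eta_1$ and $\eta_2$ vanish at $t=0$. Hence $\eta_1$ and $\eta_2$ do not depend on $t$.

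\emph{Step 3: expansion in $h$.} Write $\eta=\eta^{(0)}+h\eta^{(1)}+h^2\eta^{(2)}+O(h^3)$. By Step 1, $\eta^{(0)}=a$ is a constant, nonzero, $3$-periodic vector.

The next equation is $-\dot\eta^{(1)}=L^T\eta^{(1)}+e^{\gamma t}DB(y)^Ta$. By \eqref{eq:adj}, it has the particular solution $e^{\gamma t}b$ with $b_k=a_{k-1}\alpha^k$. The exponential $e^{\gamma t}$ occurs in no homogeneous solution. So $b_1=b_2=0$, and the homogeneous part of $\eta^{(1)}$ is constant. Thus $a_0=a_1=0$. If $3\nmid n$, then $a$ is a multiple of $\mathbf 1$, which is a contradiction. So $3\mid n$ and $a_2\ne0$.

Since $2|\gamma|$ exceeds the spectral radius of $L$, the coefficient $f$ of $e^{2\gamma t}$ in $\eta^{(2)}$ is the unique solution of
\begin{equation}\label{eq:second}
-(2\gamma+L^T)f=\beta\,DB(y')^Ta+DB(y)^Tb.
\end{equation}
The right side is $(\alpha^{2k})_k$ times a $3$-periodic sequence. Vectors of this form make up an $L^T$-invariant space, so $f$ has the same form. As $f_1=f_2=0$, it follows that $f_4=0$. The second coordinate of the left side of \eqref{eq:second} is therefore $-(2\gamma f_2+f_1-f_4)=0$. By \eqref{eq:adj}, the second coordinate of the right side is $a_2\alpha^3(\alpha^4-\alpha)\ne0$. This is a contradiction.
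\end{proof}

\subsection{Galerkin--Navier--Stokes}

\begin{proof}[Proof of Corollary \ref{cor:NSE}]
By Lemma \ref{lem:span}(b), it suffices to show that the range of the complexified $B$ spans every Fourier mode $k$ of the truncation. We label modes by integer vectors, and we compute lengths and products using the corresponding wave vectors.

In two dimensions, modes $j$ and $l$ produce a nonzero multiple of the mode $j+l$ whenever they are not parallel and have different lengths. By symmetry we may assume that $k_1\ge k_2\ge0$. Take
\[
j=\begin{cases}(0,1)&\text{if }k_2=0,\\ (1,0)&\text{if }k_2\ge1\text{ and }k_1\ge2,\\ (-1,0)&\text{if }k=(1,1).\end{cases}
\]
In each case $l=k-j$ lies in the truncation, is not parallel to $j$, and is longer than $j$. This holds for every aspect ratio.

In three dimensions, take $e_i$ not parallel to $k$, and choose $j=\pm e_i$ so that $l=k-j$ lies in the truncation. Put $a=j\times k$, and let $b\ne0$ be the component of $j$ orthogonal to $l$. The divergence-free fields $ae^{\mathrm ij\cdot x}$ and $be^{\mathrm il\cdot x}$ produce in mode $k$ a nonzero multiple of
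\[
(a\cdot l)b+(b\cdot j)a=|b|^2a,
\]
which is already orthogonal to $k$. The vectors $e_i\times k$ span $k^\perp$, as required.

Theorem \ref{thm:main} now applies. If the forcing vectors span, then $d=2$ and $m\le2$, so $\kappa\ge2/5$.
\end{proof}

\section{The optimal exponent}\label{sec:sharp}

\subsection{Invariant tori: proof of Theorem \ref{thm:sharp}(a)}

Replace $K$ by the support of Lebesgue measure restricted to $K$. A smooth function that vanishes on $K$ has zero gradient almost everywhere on $K$, and hence everywhere on $K$. Iterating, we see that $B$ and $B_0=\Omega(y)\cdot\partial_\vartheta$ agree to infinite order on $\Sigma=\mathbb T^l\times K$.

Write $\eta=a\cdot\dee\vartheta+b\cdot\dee y$ and $g=D\Omega(y)^Ta$. The lift $\tilde B_0$ of $B_0$ to covectors fixes $y$, $a$ and $g$, and satisfies $\tilde B_0b=-g$. Along an inviscid orbit in $\Sigma$ we therefore have $|\eta_t|\le C(|\eta_0|+t|g|)$. On the other hand, $p_t=p_0-t\ell_B$ by \eqref{eq:shear}. Letting $t\to\infty$ shows that
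\begin{equation}\label{eq:g}
|\ell_B|\le C|g|\quad\text{over }\Sigma.
\end{equation}

For $0<\theta'\le\theta\le1$, set
\[
\cD_\theta^2=|g|^2+\theta^2(|a|^2+|b|^2),\qquad \phi=-\frac{\theta\,b\cdot g}{\cD_\theta\cD_{\theta'}}.
\]
Then $|\phi|\le1$, and near $\Sigma$ the gradient of $\phi$ on $\cM$ is at most $C/\theta'$. Moreover,
\[
\tilde B_0\phi=\frac{\theta}{\cD_\theta\cD_{\theta'}}\Big(|g|^2-\frac{\theta^2(b\cdot g)^2}{\cD_\theta^2}-\frac{\theta'^2(b\cdot g)^2}{\cD_{\theta'}^2}\Big)\ge\theta\frac{|g|^4}{\cD_\theta^4}-\theta'.
\]

For small $\theta'$, take a smooth cutoff $\zeta(y)\in[0,1]$ that equals one on $K$, is supported within distance $\theta'$ of $K$, and satisfies $|\nabla\zeta|\le C/\theta'$. On its support, $F-B_0$ and its first derivatives are $O(\theta'^2+\eps)$. Hence $\tF(\zeta\phi)=\zeta\tilde B_0\phi+O(\theta'+\eps/\theta')$, and \eqref{eq:FI2} gives
\begin{equation}\label{eq:tori}
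\theta\int_{x\in\Sigma}\frac{|g|^4}{\cD_\theta^4}\,\dee\nu\le C\theta'+C\frac{\eps\sqrt I}{\theta'}.
\end{equation}

We may assume that $\eps I$ is small. Take $\theta=I^{-1/2}$. By Theorem \ref{thm:BL}, $\mu(\Sigma)\ge c$. By Corollary \ref{cor:lower} with $m=1$, we have $|q|\ge c\theta|\eta|$ on a set of $\nu$-measure at least $c$ lying over $\Sigma$. Since $|q-\ell_B|\le C\eps|\eta|$ and $\eps/\theta\le\eps I$, \eqref{eq:g} gives $|g|\ge c\theta|\eta|$ on that set. The left side of \eqref{eq:tori} is thus at least $c\theta$. Taking $\theta'$ to be a small constant multiple of $\theta$, we obtain $\theta^2\le C\eps\sqrt I$, that is, $I\ge c\,\eps^{-2/3}$. \qed

\subsection{The rigid body: proof of Theorem \ref{thm:sharp}(b)}

Here $B=(\alpha_1x_2x_3,\alpha_2x_3x_1,\alpha_3x_1x_2)$ with all $\alpha_i\ne0$. Let $H^k=\partial_kDB$, and let $E^{ij}$ denote the elementary matrices. Then
\[
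H^3=\alpha_1E^{12}+\alpha_2E^{21},\qquad [H^1,H^2]=\alpha_3(\alpha_2E^{21}-\alpha_1E^{12}).
\]
So the $H^k$ generate $E^{12}$ and $E^{21}$, and by symmetry all of $\mathfrak{sl}(\R^3)$. Also $B(e_k,e_k)=0$. By \cite[Section 5 and Appendix B]{BBPS}, the hypotheses of \cite[Theorem C]{BBPS} hold.

We have $m=1$, because $\det DB\not\equiv0$. The regular level curves of the first integrals $|x|^2$ and $x\cdot Mx$ form smooth families of periodic orbits. The lower bound therefore follows from part (a).

For the upper bound, write $J_t\xi_0=e^{-\eps t}\xi_t$. The pair $(x_t,\xi_t)$ has generator
\[
\mathcal G=\hat B-\eps x\cdot\nabla_x+\frac\eps2\Delta_x,\qquad \hat B=B\cdot\nabla_x+L\xi\cdot\nabla_\xi,\qquad L=DB(x).
\]
The stationary measure $\mu$ has density $\pi^{-3/2}e^{-|x|^2}$. The vector $h=(x\cdot\xi,\,Mx\cdot\xi)$ satisfies $\hat Bh=0$, and
\[
|\xi\times B|=|h_2x-h_1Mx|\le C|x||h|.
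\]
For $0<\theta<1/2$, put
\[
\beta=|B|^2+\theta,\qquad Q=|h|^2+\theta^2|\xi|^2/\beta.
\]
Then $\hat BQ=2\theta^2\beta^{-2}\big(\beta\,\xi\cdot L\xi-|\xi|^2B\cdot LB\big)$, and
\[
\big||B|^2\,\xi\cdot L\xi-|\xi|^2B\cdot LB\big|\le2\|L\|\,|B|\,|\xi|\,|\xi\times B|\le C|x|^2\sqrt\beta\,|\xi||h|.
\]
Since $Q\ge\theta|\xi||h|/\sqrt\beta$ and $Q\ge\theta^2|\xi|^2/\beta$, it follows that
\[
|\hat B\log Q|\le C\theta\,\frac{|x|+|x|^2}{\beta}.
\]
For the remaining terms, $|x\cdot\nabla_x\log Q|\le4$ by homogeneity. Using $|\Delta_x\beta^{-1}|\le C|x|^2\beta^{-2}$, we also have
\[
\Delta_x\log Q\le\frac{\Delta_xQ}{Q}\le C\Big(\frac\beta{\theta^2}+\frac{|x|^2}\beta\Big)\le C\,\frac{1+|x|^4}{\theta^2}.
\]

Where $t=|x_3|$ is the largest coordinate in absolute value, $|B|^2\ge ct^2(x_1^2+x_2^2)$. Integrating first in $(x_1,x_2)$ and using symmetry,
\[
\int\frac{|x|+|x|^2}{\beta}\,\dee\mu\le C\int_0^\infty\frac{1+t}{t}\,e^{-t^2}\log\Big(1+\frac{Ct^4}\theta\Big)\dee t\le C\log^2(1/\theta).
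\]

Now let $x_0$ have law $\mu$, and let $\xi_0$ be independent and uniform on the sphere. For fixed $\theta$, both $\nabla_x\log Q$ and $\log Q-2\log|\xi|$ are bounded by polynomials in $|x|$. Also $\E\log|J_T\xi_0|\ge\E\log\|J_T\|-C$. Apply It\^o's formula to $\log Q$ on $[0,T]$, take expectations, divide by $T$ and let $T\to\infty$. This gives
\[
2(\lambda_1+\eps)\le C\theta\log^2(1/\theta)+C\eps\theta^{-2}.
\]
The choice $\theta=\eps^{1/3}$ finishes the proof. \qed

\end{document}
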